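\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{The rate of convergence in the Parisi formula\\ for mixed $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, at any fixed temperature, the free energy of a mixed $p$-spin model without external field is within $O(N^{-3/4}\log^3N)$ of the value given by the Parisi formula. Odd interactions are allowed. The previous bounds were $N^{-2/3}$ for the Sherrington--Kirkpatrick model and $N^{-1/4}$ for general mixtures. In particular, the finite-size correction in the low temperature Sherrington--Kirkpatrick model is not of the predicted order $N^{-2/3}$. With a Gaussian external field we obtain the rate $N^{-1/2}\log^3N$.
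\end{abstract}

\noindent\textit{Key words and phrases.} Sherrington--Kirkpatrick model, free energy, finite-size corrections, cavity method.

\section{Introduction and main result}

Parisi's formula \cite{Parisi} for the limiting free energy of the Sherrington--Kirkpatrick (SK) model \cite{SK} was proved by F.~Guerra \cite{Guerra} and M.~Talagrand \cite{TP} for even mixtures, and by D.~Panchenko \cite{P} for all mixed $p$-spin models. The argument in \cite{P} passes to a subsequential limit in order to use ultrametricity, so it gives no rate of convergence. For the SK model at low temperature, the simulations in \cite{Billoire} and the replica analysis in \cite{ABMM} predict an error of order $N^{-2/3}$. P.~M.~Aronow and P.~Lopatto \cite{AL} recently proved that, at zero external field, this error lies between $cN^{-11/12}$ and $CN^{-2/3}$. Building on their method, F.-H.~Ho \cite{Ho} obtained the rate $N^{-1/4}$ for a class of models that includes odd interactions. We will show that, without external field, the error is at most $N^{-3/4}$ up to logarithms for every mixture. Thus the predicted exponent $2/3$ is not the true one.

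Let $(\beta_p)_{p\geq1}$ satisfy $\sum_p2^p\beta_p^2<\infty$ and set
\[
\xi(x)=\sum_{p\geq1}\beta_p^2x^p,\qquad \theta(x)=x\xi'(x)-\xi(x).
\]
The mixed $p$-spin Hamiltonian is the centered Gaussian process on $\Sigma_N=\{-1,+1\}^N$ with covariance
\begin{equation}
\e H_N(\sigma^1)H_N(\sigma^2)=N\xi(R_{1,2}),\qquad R_{1,2}=\frac1N\sum_{i\leq N}\sigma_i^1\sigma_i^2.
\end{equation}
The term $p=1$ is a Gaussian external field. Let $Z_N=\sum_{\sigma}\exp H_N(\sigma)$ and $F_N=N^{-1}\e\log Z_N$. Given the distribution function $m$ of a probability measure on $[0,1]$, let $\Psi$ solve
\begin{equation}\label{pde}
\partial_r\Psi+\frac{\xi''(r)}2\bigl(\Psi_{xx}+m(r)\Psi_x^2\bigr)=0,\qquad \Psi(1,x)=\log2\ch x,
\end{equation}
and, for a standard Gaussian $z$, define
\begin{equation}
\PP(m)=\e\Psi(0,\beta_1z)-\frac12\int_0^1m(r)\,d\theta(r),\qquad \PP^*=\min_m\PP(m).
\end{equation}
The main result of \cite{P} is that $F_N\to\PP^*$. Below, $c$ and $C$ denote positive constants that depend only on $\xi$.

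\begin{theorem}\label{Th1}
Let $N\geq2$. If $\beta_1=0$, then
\begin{equation}\label{main}
|F_N-\PP^*|\leq CN^{-3/4}\log^3N.
\end{equation}
For arbitrary $\beta_1$,
\begin{equation}\label{mainfield}
|F_N-\PP^*|\leq CN^{-1/2}\log^3N.
\end{equation}
\end{theorem}

The proof also gives polynomial superconcentration for all mixtures without external field. For the SK model itself, the sharp order $N^{1/3}$ of the variance is obtained in \cite{OAI}.

\begin{corollary}\label{Cor}
If $\beta_1=0$, then $\Var(\log Z_N)\leq CN^{2/5}\log^3N$. If also $\beta_2=0$, then $\Var(\log Z_N)\leq CN^{1/4}\log^3N$.
\end{corollary}

We do not claim that $3/4$ is optimal. A calculation in \cite{PST} that keeps only the longitudinal fluctuations gives an exponent close to $4/5$ for the SK model, and we have not been able to prove or disprove this value. Our constants depend on the temperature, so the theorem says nothing about the ground state energy. A deterministic external field is not covered, because it breaks a symmetry that we use.

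\section{Proof}

The framework is that of \cite{AL}. From that paper, which treats the SK model, we take the minimization of an interpolated fractional moment at finite $N$ and the resulting optimality conditions. We also take the use of the Brascamp--Lieb inequality together with gauge symmetry, and the passage from fractional moments to the free energy by convexity. There are two further ingredients. The first is a bound on the \emph{third} moment of the overlap fluctuations (Proposition \ref{PropConc}). The second is that, in the Aizenman--Sims--Starr scheme \cite{ASS}, the terms of second order in these fluctuations cancel exactly (Proposition \ref{PropCav}). As a result, an auxiliary field of strength $\eps$ costs only $\eps^3+(N\eps)^{-1}$, up to logarithms, and we can take $\eps\approx N^{-1/4}$. Neither ultrametricity nor the Parisi formula is assumed.

\medskip
\textit{The Parisi functional.} If $\xi$ is linear, then $F_N=\PP^*$, so we assume that $\xi''>0$ on $(0,1]$. Given $m$, let
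\[
dX_r=\xi''m\Psi_x(r,X_r)\,dr+\sqrt{\xi''}\,dB_r,\qquad X_0=\beta_1z,
\]
where $B$ is a Brownian motion, and let
\[
\Gamma(r)=\e\Psi_x(r,X_r)^2,\qquad G(q)=\int_q^1\xi''(r)(\Gamma(r)-r)\,dr.
\]
We recall some facts from \cite{AC,JT,Chen}. The function $\Psi$ is even in $x$, its $x$-derivatives of positive order are bounded and continuous, $|\Psi_x|<1$ and $0<\Psi_{xx}\leq1$. Along $X$,
\begin{equation}\label{ito}
d\Psi_x=\sqrt{\xi''}\,\Psi_{xx}\,dB,\qquad d\Psi_{xx}=-\xi''m\Psi_{xx}^2\,dr+\sqrt{\xi''}\,\Psi_{xxx}\,dB.
\end{equation}
We have
\begin{equation}\label{control}
\e\Psi(0,X_0)=\max_a\e\Bigl[\log2\ch\Bigl(X_0+\int_0^1\xi''ma\,dr+\int_0^1\sqrt{\xi''}\,dB\Bigr)-\frac12\int_0^1\xi''ma^2\,dr\Bigr],
\end{equation}
where the maximum is over progressively measurable $|a|\leq1$ and is attained at $a_r=\Psi_x(r,X_r)$. The functional $\PP$ is convex, and its derivative at $m$ in the direction $\tilde m-m$ is
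\begin{equation}\label{firstvar}
\frac12\int_0^1\xi''(\tilde m-m)(\Gamma-r)\,dr=\frac12\int G\,d(\tilde m-m).
\end{equation}
Thus $m$ is a minimizer if and only if $G$ is minimal at every point of the support of $dm$. In that case $\Gamma(q)=q$ and $\Gamma'(q)\leq1$ at every positive point of the support. These facts remain true if $\xi$ is replaced by a smooth convex function $\zeta$, and we then write $\theta_\zeta$ and $\PP_\zeta$.

Let $m^*$ minimize $\PP$. For the SK model, estimates like those in the next lemma were proved in \cite{AL}; see also \cite{Pei} for sharp forms and for the sign of $\Psi_{xxxx}$ at the origin. We need no assumption on the support of $dm^*$.

\begin{lemma}\label{LemP}
Suppose that $\beta_1=0$.
\begin{itemize}
\item[(i)] There is $c_0\in(0,1]$ such that $m^*(r)\geq c_0r$ on $[0,1]$.
\item[(ii)] $\PP(m^*\vee s)\leq\PP^*+Cs^5$ for $s\in(0,1)$.
\item[(iii)] If $\beta_2\neq0$, $t\in(0,1]$ and $m\leq c_0t/4$ on $[0,t)$, then $\PP(m)\geq\PP^*+ct^5$.
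\end{itemize}
\end{lemma}

\begin{proof}
Here $\Psi,X,\Gamma$ and $G$ correspond to $m^*$.

(i) The odd function $v=-\Psi_{xxx}$ solves
\[
\partial_rv+\tfrac12\xi''v_{xx}+\xi''m^*\Psi_xv_x+3\xi''m^*\Psi_{xx}v=0,
\]
and $v(1,x)=2\tanh x/\ch^2x$. By the Feynman--Kac formula, for $x\in(0,1]$, $v(r,x)$ is at least the expectation of $v(1,X_1)$ on the event that $X$, started from $x$ at time $r$, stays in $(0,2)$. The Girsanov density of $X$ with respect to the driftless process is $\exp\int m^*\,d\Psi(r,X_r)$. Integrating by parts, we see that it is bounded below on paths that stay in $[-2,2]$. Since $v(1,x)\geq c\sin(\pi x/2)$ on $[0,2]$, and this sine is an eigenfunction of Brownian motion killed outside $(0,2)$, we get $|v(r,x)|\geq c|x|$ for $|x|\leq1$. The same change of measure now gives $\e\Psi_{xxx}(r,X_r)^2\geq c\xi'(r)$.

Let $q>0$ be in the support of $dm^*$. By (\ref{ito}), $\Gamma'=\xi''\e\Psi_{xx}^2$. Since $\xi'''\geq0$ and $\Gamma(0)=0$,
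\[
0\geq q\Gamma'(q)-\Gamma(q)=\int_0^qr\Gamma''(r)\,dr\geq\int_0^qr\xi''(r)^2\bigl(c\xi'(r)-2m^*(q-)\bigr)\,dr.
\]
The weight $r\xi''(r)^2$ is increasing, so $m^*(q-)\geq c\xi'(q/2)\geq c\xi'(q)$. Also, $\xi'(q)\geq\Gamma(q)=q$. Thus $m^*(q-)\geq c_0q$. Either $m^*(r)=1$, or we can apply this to the first support point after $r$, or to support points decreasing to $r$. This proves (i).

(ii) Let $m=m^*\vee s$ and let $\tilde\Psi$ be the corresponding solution of (\ref{pde}). By (i), $t=\inf\{r:m^*(r)\geq s\}\leq Cs$. Subtracting the two equations gives
\[
\PP(m)-\PP^*=\frac12\int_0^t\xi''(m-m^*)\bigl(\e\Psi_x(r,\tilde X_r)^2-r\bigr)\,dr,
\]
where $\tilde X$ has the same noise as $X$ and has drift $\xi''m(\Psi_x+\tilde\Psi_x)/2$. On $[0,t)$ both drifts are bounded by $Cs|x|$. Hence $\|X_r\|_2,\|\tilde X_r\|_2\leq Cs^{1/2}$ and $\|X_r-\tilde X_r\|_2\leq Cs^{5/2}$. Replacing $\tilde X$ by $X$ therefore changes the expectation by $O(s^3)$ and the integral by $O(s^5)$. What remains is (\ref{firstvar}). It vanishes because, by (i), $0$ is in the support of $dm^*$, so that $dm$ is carried by this support.

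(iii) Let $a_r=\Psi_x(r,X_r)$ and $g(r)=\int_r^1\xi''(m-m^*)$. The random variable
\[
Y=\int_0^1\xi''(m-m^*)a\,dr=\int_0^1g\sqrt{\xi''}\,\Psi_{xx}\,dB
\]
is bounded, so $\log\ch(X_1+Y)\geq\log\ch X_1+a_1Y+cY^2/\ch^2X_1$. Use the control $a$ in (\ref{control}) for $m$. Since $a$ is a martingale, the terms of first order add up to (\ref{firstvar}), which is nonnegative. Therefore $\PP(m)-\PP^*\geq c\,\e(Y^2/\ch^2X_1)$.

Let $Z=\int_0^1g\sqrt{\xi''}\,dB$. By (\ref{ito}), $\e\Psi_{xx}(r,X_r)\geq\e\ch^{-2}X_1\geq c$, so $\e YZ\geq c\,\e Z^2$. Since $Z$ is Gaussian, $\e Z^2\ch^2X_1\leq C\e Z^2$. The Cauchy--Schwarz inequality gives $\e(Y^2/\ch^2X_1)\geq c\,\e Z^2\geq c\int g^2$. Finally, $g'\geq ct$ on $[t/2,t)$ by (i), so $\int g^2\geq ct^5$.
\end{proof}

The auxiliary field will need a variance that grows at a positive rate. When $\beta_2=0$, this requires modifying $\xi$ near the origin.

\begin{lemma}\label{LemChi}
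There are smooth functions $\chi_+\geq0\geq\chi_-$ on $[0,1]$ such that $\chi_+(0)=\chi_\pm'(0)=0$, $\xi''+\chi_\pm''>0$ on $[0,1]$, and
\[
\min\PP_{\xi+\eps\chi_+}=\PP^*\qquad\text{for all }\eps\in[0,1].
\]
If $\beta_2\neq0$, then $\chi_\pm=0$. If $\beta_2=0$, they vanish on $[q_1,1]$ for some $q_1\in(0,1)$ such that $m^*$ is constant on $[0,q_1]$, and $m^*(0)>0$ if and only if $\beta_1=0$.
\end{lemma}

\begin{proof}
Let $\beta_2=0$. If $\beta_1=0$, choose $q_1$ so that $\xi''\leq1/4$ on $[0,q_1]$. Then $\Gamma(r)<r$ on $(0,q_1]$, this interval carries no mass, and $m^*(0)>0$ by Lemma \ref{LemP}(i). If $\beta_1\neq0$, choose $0<q_1<\Gamma(0)$. Then $G$ is strictly decreasing near each point of $[0,q_1]$, so $m^*(q_1)=0$.

Take a smooth $\omega\geq0$ equal to $1$ on $[0,q_1/2]$ and to $0$ on $[q_1,1]$, and let $\chi_+=c\,x^2\omega$ and $\chi_-=c\,(x^2-1)\omega$ with $c$ small. Since $m^*$ is constant on $[0,q_1]$, passing from $\xi$ to $\xi+\eps\chi_+$ only changes time inside this interval. It does not change $\PP(m^*)$, or $G$ on $\{0\}\cup[q_1,1]$. The new function $\Gamma(r)-r$ still has constant sign on $(0,q_1]$, so the new $G$ is monotone there. Thus $m^*$ remains a minimizer.
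\end{proof}

\textit{The interpolating system.} Let $\chi$ be one of $\chi_\pm$ and let $\zeta=\xi+\chi$. Fix $n\geq1$, $s\in(0,1)$ and $\eps\in(0,1]$. For a probability measure $\nu$ on $[0,1]$, let
\[
m(r)=s+(1-s)\nu([0,r]),\qquad q(u)=\inf\{r\in[0,1]:m(r)\geq u\}.
\]
Then $q(u)=0$ for $u\leq s$, and $q(u)$ is in the support of $\nu$ for $s<u<1$. Let $H$ be the Gaussian process on $\Sigma_n$ with covariance $n[(1-\eps)\xi(R_{1,2})+\eps\beta_1^2R_{1,2}]$. Let $\Phi$ solve on $[0,1]\times\mathbb R^n$
\[
\partial_r\Phi+\frac{\eps\zeta''}2\bigl(\Delta\Phi+m|\nabla\Phi|^2\bigr)=0,\qquad\Phi(1,x)=\log\sum_\sigma e^{H(\sigma)+x\cdot\sigma},
\]
and define
\[
A_n(\eps,\nu)=\frac1s\log\e e^{s\Phi(0,0)}-\frac{n\eps}2\Bigl(\theta(1)-\int_s^1\theta_\zeta(q(u))\,du\Bigr),\qquad\A_n(\eps)=\min_\nu A_n(\eps,\nu).
\]
At $\eps=0$ this gives
\begin{equation}\label{fN}
\A_n(0)=nf_n(s),\qquad f_n(s)=\frac1{ns}\log\e Z_n^s.
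\end{equation}

We now tilt the law of $H$ by $e^{s\Phi(0,0)}$. Given $H$, let
\[
dX_r=\eps\zeta''m\nabla\Phi(r,X_r)\,dr+\sqrt{\eps\zeta''}\,dB_r,\qquad X_0=0,
\]
in $\mathbb R^n$, and sample $\sigma$ with probability proportional to $e^{H(\sigma)+X_1\cdot\sigma}$. Expectations involving $(H,X,\sigma)$ refer to this joint law. By Girsanov's theorem and integration by parts, its density, relative to the Gaussian law of $H$ and of the driftless process, is proportional to
\begin{equation}\label{density}
\exp\Bigl(H(\sigma)+X_1\cdot\sigma-\int_s^1\Phi(q(u),X_{q(u)})\,du\Bigr).
\end{equation}
Let $\FF(r)$ be generated by $H$ and by $X$ up to time $r$. Put
\[
M(r)=\e(\sigma|\FF(r))=\nabla\Phi(r,X_r),\qquad V(r)=\operatorname{Cov}(\sigma|\FF(r)),\qquad D(r)=\nabla^2\Phi(r,X_r).
\]
A subscript $u\in(0,1)$ will mean evaluation at time $q(u)$; for example, $M_u=M(q(u))$. As in (\ref{ito}), $dM=\sqrt{\eps\zeta''}\,D\,dB$, and $D$ has drift $-\eps\zeta''mD^2$. Also, $V$ has drift $-\eps\zeta''D^2$ and $V(1)=D(1)$. Fubini's theorem gives
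\begin{equation}\label{hess}
D_u=\int_0^1\e(V_{u\vee v}|\FF_u)\,dv,\qquad\text{so that}\qquad uV_u\preceq D_u\preceq V_u.
\end{equation}
Write $(x,y)=n^{-1}x\cdot y$ and $\|x\|^2=(x,x)$. Take two copies of $(X,\sigma)$ that are conditionally independent given $\FF_u$, and let
\[
R_u=(\sigma^1,\sigma^2),\qquad\delta_u=R_u-q(u).
\]

For fixed $n$, the function $\Phi$, its derivatives and the law of $(H,X,\sigma)$ depend continuously on $\nu$, by the usual stability of the Parisi equation. So the minimum over $\nu$ is attained, and relations asserted for all $\nu$ need only be checked when $\nu$ has finitely many atoms $r_1<\dots<r_k$.

In that case, let $(w_\alpha)_{\alpha\in\mathbb N^k}$ be the Ruelle probability cascade with parameters $s<m(r_1)<\dots<m(r_{k-1})$. If two leaves share exactly $j$ initial coordinates, we set $\iota=1$ and $q=r_j$ for $j\geq1$, and $\iota=q=0$ for $j=0$. For a centered Gaussian process $\HH(\sigma,\alpha)$, let
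\[
\hat F(\HH)=\e\log\sum_{\sigma,\alpha}w_\alpha\exp\bigl(\HH-\tfrac12\e\HH^2\bigr),
\]
and let $\langle\cdot\rangle$ be the corresponding Gibbs average. Let $\HH_{n,\eps}$ have covariance $\iota n[(1-\eps)\xi(R)+\eps\zeta'(q)R]$, where $R$ is the overlap. The standard properties of the cascades (Chapter 14 in \cite{SG2}) give
\begin{equation}\label{rpc}
\begin{gathered}
A_n(\eps,\nu)=\hat F(\HH_{n,\eps})+\frac n2\xi(1)+\frac{n\eps}2\int_s^1\theta_\zeta(q(u))\,du,\\
\e\langle\iota f(R,q)\rangle=\int_s^1\e f(R_u,q(u))\,du.
\end{gathered}
\end{equation}
By Gaussian integration by parts, for every $\nu$,
\begin{equation}\label{deps}
\partial_\eps A_n(\eps,\nu)=\frac n2\int_s^1\e\bigl[\xi(R_u)-\zeta'(q(u))R_u+\theta_\zeta(q(u))\bigr]\,du.
\end{equation}

Suppose now that $\nu$ is a minimizer, and let $\Gamma_n(r)=\e\|M(r)\|^2$. Linearizing the equation for $\Phi$ gives the analogue of (\ref{firstvar}). Hence
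\begin{equation}\label{Gn}
G_n(q)=\int_q^1\zeta''(\Gamma_n-r)\,dr\quad\text{is minimal on the support of }\nu.
\end{equation}
Since $\Gamma_n(1)<1$, the point $1$ is not in the support. If $0$ is in the support, then $\Gamma_n(0)\leq0$, so $\Gamma_n(0)=0$. Thus $\Gamma_n(q)=q$ and $\Gamma_n'(q)\leq1$ at every point of the support. Since $\Gamma_n'=\eps\zeta''\e\tr D^2/n$, we obtain, for $s<u<1$,
\begin{equation}\label{contact}
\e R_u=\e\|M_u\|^2=q(u),\qquad n^{-2}\e\tr D_u^2\leq C\eta,\qquad\text{where }\eta=\frac1{n\eps}.
\end{equation}

\textit{Concentration of the overlap.} Let
\[
L=\log(3n/s),\qquad K=\max\Bigl(1,\sup_{s<u<1}\frac{q(u)}u\Bigr)\leq\frac1s.
\]

\begin{proposition}\label{PropConc}
If $\nu$ minimizes $A_n(\eps,\cdot)$, then
\begin{align}
\int_s^1\e|\delta_u|^3\,du&\leq CK\eta L^3,\label{third}\\
\int_s^1\e\delta_u^2\,du&\leq CL^2\bigl(\eta s^{-1}+\eta^{2/3}s^{-1/3}\bigr).\label{second}
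\end{align}
\end{proposition}

The proof uses two lemmas. Define
\[
Q_u=\|M_u\|^2,\qquad S_u=(\sigma,M_u),\qquad T_u=2S_u-Q_u,
\]
\[
\kappa(u)=n^{-2}\e\tr(D_uV_u),\qquad\rho(u)=n^{-2}\e M_u^TD_uM_u,\qquad h=\kappa+\rho.
\]
Note that $h(u)=n^{-2}\e\sigma^TD_u\sigma$. At a minimizer, (\ref{hess}) and (\ref{contact}) give
\begin{equation}\label{kappa}
\kappa(u)\leq C\eta/u\qquad\text{for }s<u<1.
\end{equation}
The first inequality in the next lemma is due to \cite{AL}.

\begin{lemma}\label{LemBL}
For any $\nu$ and any bounded measurable $\phi$ on $(s,1)$,
\[
\Var\int_s^1\phi T_u\,du\leq4\int_s^1\phi^2\kappa\,du,\qquad\Var\int_s^1\phi Q_u\,du\leq4\int_s^1\phi^2\rho\,du.
\]
\end{lemma}

\begin{proof}
Let $\nu$ have finite support. Then only a finite-dimensional Gaussian vector $y$ is involved, and $H$ and the relevant values of $X$ are linear in $y$. By H\"older's inequality, $\Phi$ is jointly convex in $(H,x)$. Let $\mathbf D_u\succeq0$ be the Hessian in $y$ of $\Phi(q(u),X_{q(u)})$. By (\ref{density}), the conditional density of $y$ given $\sigma$ is $e^{-U}$, where $\nabla^2U=\mathrm{Id}+\int_s^1\mathbf D_u\,du$.

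Let $f=\int\phi\,g(M_u,\sigma)\,du$ and $a_u=\phi(u)\nabla_Mg(M_u,\sigma)$. For any direction $w$, the Cauchy--Schwarz inequality for the Hessian of $\Phi$ in $(H,x)$ gives
\[
|w\cdot\nabla f|\leq\int(w^T\mathbf D_uw)^{1/2}(a_u^TD_ua_u)^{1/2}\,du\leq(w^T\nabla^2Uw)^{1/2}\Bigl(\int a_u^TD_ua_u\,du\Bigr)^{1/2}.
\]
By the Brascamp--Lieb inequality \cite{BL},
\[
\Var(f|\sigma)\leq\e\bigl(\nabla f^T(\nabla^2U)^{-1}\nabla f\,\big|\,\sigma\bigr)\leq\e\Bigl(\int a_u^TD_ua_u\,du\,\Big|\,\sigma\Bigr).
\]
For $\tau\in\Sigma_n$, the map $(H,X,\sigma)\to(H(\tau\,\cdot),\tau X,\tau\sigma)$, with coordinatewise products, preserves the joint law. It also preserves $T_u$ and $Q_u$. So in both cases $\e(f|\sigma)$ is constant. It remains to note that $\nabla_MT=2(\sigma-M)/n$ and $\nabla_MQ=2M/n$.
\end{proof}

The optimality conditions control $\kappa$ but not $\rho$. For $\rho$ we use an integration by parts of Ghirlanda--Guerra type \cite{GG}.

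\begin{lemma}\label{LemRho}
At a minimizer, $\int_s^1h\,du\leq C\eta L^2$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth on $[0,1]$ with $\psi(0)=0$, and write $\psi_u=\psi(q(u))$, so that $\psi_u=0$ for $u\leq s$. Let $a=\sigma$, or let $a=M(r_0)$ if $\psi$ vanishes on $[r_0,1]$. Set
\[
I=\int\psi_u^2\rho\,du,\qquad k=\int\psi_u^2\kappa\,du,\qquad E=\eta\,\e\|a\|^2\int_0^1\frac{\psi'(r)^2}{\zeta''(r)}\,dr.
\]
We first show that, for every $\nu$,
\begin{equation}\label{I}
I\leq C(kL+E).
\end{equation}

Let $\nu$ have finite support, and include $X_{r_0}$ among the variables if $a=M(r_0)$. Let $\partial$ be the derivative along the shift $X_r\to X_r+\lambda\psi(r)a$. This shift does not change $a$, so $\e\,\partial f=\e f\partial U$, with $U$ as in the previous proof. Put
\[
\Lambda=\int\psi_u(a,M_u)\,du,\qquad I'=n^{-2}\e\int\psi_u^2a^TD_ua\,du.
\]
By Jensen's inequality, $I'\geq I$. We have $\e\,\partial U=0$ and $\e\Lambda\partial U=nI'$. We also have $\e(\partial U)^2=\e\,\partial^2U\leq n^2(I'+E)$, where $n^2E$ bounds the Cameron--Martin energy of the shift. Hence $I'^2\leq(I'+E)\Var\Lambda$, which implies $I'\leq\Var\Lambda+E$. Since $\Lambda$ is a conditional expectation of $\int\psi_uS_u\,du$,
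\begin{equation}\label{ggineq}
I\leq\Var\int\psi_uS_u\,du+E.
\end{equation}

Let $Y_u=\psi_uM_u$, and write $\int\psi_uS_u\,du=\mathcal T-\mathcal B$, where
\[
\mathcal T=\int\psi_uT_u\,du,\qquad\mathcal B=\int(Y_u,\sigma-M_u)\,du.
\]
For an $\FF_v$-measurable vector $x$, let $[x]_v^2=n^{-2}\e x^TV_vx$. By (\ref{hess}) and the martingale property, with integrals over $(0,1)^2$,
\[
I=\iint[Y_u]^2_{u\vee v}\,du\,dv,\qquad\e\mathcal B^2=n^{-2}\iint\e Y_u^TV_{u\vee v}Y_v\,du\,dv.
\]
Therefore
\[
I-\e\mathcal B^2=J:=\iint_{u<v}[Y_u-Y_v]_v^2\,du\,dv\geq0.
\]
Since $\Var\mathcal T\leq4k$ by Lemma \ref{LemBL}, (\ref{ggineq}) gives
\begin{equation}\label{J}
J\leq4k+4\sqrt{kI}+E.
\end{equation}
Next, Lemma \ref{LemBL} also gives
\[
4\Bigl[\int_0^vY_u\,du\Bigr]_v^2=\e\Var\Bigl(\int_0^v\psi_uT_u\,du\,\Big|\,\FF_v\Bigr)\leq4k.
\]
Writing $vY_v=\int_0^v(Y_v-Y_u)\,du+\int_0^vY_u\,du$, we get
\[
v[Y_v]_v^2\leq2\int_0^v[Y_v-Y_u]_v^2\,du+\frac{2k}v.
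\]
Hence
\[
I=\iint_{u<v}\bigl([Y_u]_v^2+[Y_v]_v^2\bigr)\,du\,dv\leq2J+3\int_s^1v[Y_v]_v^2\,dv\leq8J+6kL.
\]
Together with (\ref{J}), this proves (\ref{I}).

Now let $\nu$ be a minimizer. Consider $t=2^{-j}$, $j\geq1$, such that $[t,2t]$ contains a point $r$ of its support. If $t\geq1/8$, take $a=\sigma$ and a fixed $\psi$ equal to $1$ on $[1/8,1]$. If $t<1/8$, take $a=M(4t)$ and $0\leq\psi\leq1$ supported in $[t/2,4t]$, equal to $1$ on $[t,2t]$, with $|\psi'|\leq C/t$. In the latter case (\ref{Gn}) gives $G_n(r)\leq G_n(8t)$. As $\Gamma_n$ is nonnegative and nondecreasing, it follows that $\e\|a\|^2=\Gamma_n(4t)\leq Ct$. So $E\leq C\eta$ in both cases.

Sum (\ref{I}) over the at most $CL$ values $t\geq1/(2n)$. The supports of the functions $\psi$ have bounded overlap, and $\int_s^1\kappa\leq C\eta L$ by (\ref{kappa}), so the sum is at most $C\eta L^2$. For the remaining $u$, we have $\rho(u)\leq\e Q_u=q(u)\leq1/n\leq\eta$, because $D_u\preceq n\,\mathrm{Id}$.
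\end{proof}

\begin{proof}[Proof of Proposition \ref{PropConc}]
By (\ref{hess}),
\begin{equation}\label{RQ}
\e(R_u-Q_u)^2=n^{-2}\e\bigl(\tr V_u^2+2M_u^TV_uM_u\bigr)\leq2h(u)/u.
\end{equation}

To control $Q_u$, let $T_-$ and $T_+$ be the averages of $T_v$ over $(u-\ell,u)$ and $(u,u+\ell)$. Since $M$ is a martingale,
\[
\e(T_-|\FF_u)\leq Q_u\leq\e(T_+|\FF_u),
\]
and $\e T_v=q(v)$ by (\ref{contact}). Fix $\lambda\in(0,1]$ and a dyadic block $U_j=(v,2v)\cap(s,1)$, $v=2^js$. Split it into at most $1+2\lambda^{-1}\sup_{U_j}q$ intervals on each of which $q$ varies by at most $\lambda/2$. If $u$ is at distance $\ell$ from the endpoints of its interval, then Lemma \ref{LemBL}, (\ref{kappa}) and Chebyshev's inequality give
\[
\p(|Q_u-q(u)|>\lambda)\leq\min\Bigl(1,\frac{C\eta}{v\lambda^2\ell}\Bigr).
\]
Since $\eta\geq1/n$, integrating in $u$ gives
\begin{equation}\label{Qtail}
\int_{U_j}\p(|Q_u-q(u)|>\lambda)\,du\leq\frac{C\eta L}{v\lambda^2}\Bigl(1+\frac{\sup_{U_j}q}\lambda\Bigr).
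\end{equation}
Using this for $\lambda\geq\lambda_0=(\eta L/v^2)^{1/3}$, we get
\[
\int_{U_j}\Var Q_u\,du\leq v\lambda_0^2+\frac{C\eta L}{v\lambda_0}\leq C(\eta L)^{2/3}v^{-1/3}.
\]
Summing over the blocks and using (\ref{RQ}) and Lemma \ref{LemRho} proves (\ref{second}).

For (\ref{third}), write $\e|\delta_u|^3=3\int_0^2\lambda^2\p(|\delta_u|>\lambda)\,d\lambda$. The range $\lambda\leq1/n$ contributes at most $\eta$. In the range $1/n\leq\lambda\leq16Ku$, use
\[
\p(|\delta_u|>\lambda)\leq\p(|R_u-Q_u|>\lambda/2)+\p(|Q_u-q(u)|>\lambda/2).
\]
After integration in $\lambda$ and $u$, the first term contributes at most $CK\int h$ by (\ref{RQ}). Since $\sup_{U_j}q\leq2Kv$, (\ref{Qtail}) shows that the second contributes at most $CK\eta L^2$ on each of the at most $CL$ blocks.

Finally, let $16Ku\leq\lambda\leq2$ and put $\ell=\lambda/(16K)\in[u,1/8]$. For each of the two copies, let $\bar M^i$ and $\bar Q^i$ be the averages of $M_v^i$ and $Q_v^i$ over $v\in(\ell,2\ell)$. Then
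\[
R_u=(\sigma^1-\bar M^1,\sigma^2)+(\bar M^1,\sigma^2-\bar M^2)+(\bar M^1,\bar M^2).
\]
By Jensen's inequality and (\ref{hess}),
\[
\e\bigl((\sigma-\bar M)(\sigma-\bar M)^T\big|\FF_u\bigr)\preceq D_u/\ell,\qquad\e(\bar M\bar M^T|\FF_u)\preceq\e(\sigma\sigma^T|\FF_u).
\]
By conditional independence, each of the first two terms has second moment at most $h(u)/\ell$. The third is bounded in absolute value by $(\bar Q^1+\bar Q^2)/2$. Moreover, $\e\bar Q^i\leq2K\ell=\lambda/8$ and $q(u)\leq\lambda/16$. So Lemma \ref{LemBL} gives
\[
\lambda^2\p(|\delta_u|>\lambda)\leq C\Bigl(\frac{h(u)}\ell+\frac1{\ell^2}\int_\ell^{2\ell}h\,dv\Bigr).
\]
Since $d\lambda=16K\,d\ell$, the integral of this over $s<u\leq\ell\leq1/8$ is at most $CKL\int h$. Lemma \ref{LemRho} finishes the proof.
\end{proof}

\textit{Guerra's interpolation.} By (\ref{deps}), $\A_N$ is $CN$-Lipschitz. Wherever it is differentiable, its derivative equals (\ref{deps}) at a minimizer. By (\ref{contact}), this is
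\begin{equation}\label{envelope}
\A_N'(\eps)=\frac N2\int_s^1\bigl[\e\xi(R_u)-\xi(q(u))-\chi(q(u))\bigr]\,du.
\end{equation}
Since $\e\delta_u=0$ and $\xi''(q(u))\geq0$, Taylor's formula gives
\begin{equation}\label{taylor}
-C\e|\delta_u|^3\leq\e\xi(R_u)-\xi(q(u))\leq C\e\delta_u^2.
\end{equation}
The lower bound takes the place of the positivity principle for odd $p$. At $\eps=1$ the spins decouple, and
\[
\frac{A_N(1,\nu)}N=\frac1s\log\e e^{s\Psi(0,\beta_1z)}-\frac12\theta(1)+\frac12\int_s^1\theta_\zeta(q(u))\,du,
\]
where $\Psi$ corresponds to $\zeta$ and $m$. The first term exceeds $\e\Psi(0,\beta_1z)$ by an amount between $0$ and $s\beta_1^2/2$.

Take $\chi=\chi_-$ and let $\nu$ correspond to $m^*\vee s$. If $\beta_1=\beta_2=0$, assume that $s=m^*(0)$. By Lemma \ref{LemChi}, either $\chi=0$ or $\nu$ has no mass in $[0,q_1]$, so the last display is unchanged if $\zeta$ is replaced by $\xi$. Integrating (\ref{envelope}), and using (\ref{third}) with $K\leq1/s$ for $\eps\geq1/N$, we get
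\begin{equation}\label{upper}
f_N(s)\leq\PP(m^*\vee s)+\frac{s\beta_1^2}2+\frac{CL^4}{Ns}.
\end{equation}

We can now prove (\ref{mainfield}) when $\beta_1\neq0$; the case $\beta_1=0$ will follow from (\ref{main}). Take $s=N^{-1/2}$. Gaussian concentration gives $0\leq f_N(s)-F_N\leq Cs$, and (\ref{second}) gives
\[
\int_0^1\int_s^1\e\delta_u^2\,du\,d\eps\leq CN^{-1/2}\log^3N.
\]
With $\chi=\chi_+$, we have $\A_N(1)\geq N\min\PP_\zeta=N\PP^*$. So (\ref{envelope}) and (\ref{taylor}) give the lower bound on $F_N$. With $\chi=\chi_-$, we have $\A_N(1)\leq N(\PP^*+Cs)$ as above. The same two formulas give the upper bound, since $|\delta_u|^3\leq2\delta_u^2$.

\medskip
\textit{The Aizenman--Sims--Starr scheme.} From now on $\beta_1=0$ and $\chi=\chi_+$. We add one spin and lower $\eps$ at the same time.

\begin{proposition}\label{PropCav}
Let $n\geq2$, $0<\eps\leq\eps'\leq1$ and $\gamma=(n-1)(\eps'-\eps)\leq1$. If $\nu$ minimizes $A_n(\eps,\cdot)$, then
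\[
\A_n(\eps)-\A_{n-1}(\eps')\geq\PP_{\xi+\eps\chi}(m)-C\Bigl(\int_s^1\e|\delta_u|^3\,du+\gamma^3+\frac1n\Bigr),
\]
where $\delta_u$ refers to the system with parameters $(n,\eps,\nu)$.
\end{proposition}

\begin{proof}
For an arbitrary $\nu$, set
\[
d=\Bigl(\int_s^1\e|\delta_u|^3\,du\Bigr)^{1/3}+\frac1n,\qquad b=\int_s^1|\e\delta_u|\,du.
\]
We will show that
\begin{equation}\label{cavity}
A_n(\eps,\nu)-A_{n-1}(\eps',\nu)=\PP_{\xi+\eps\chi}(m)+\frac\gamma2\int_s^1\chi(q(u))\,du+O\Bigl(d^3+\gamma d^2+b+\frac1n\Bigr).
\end{equation}
This suffices, since $\chi\geq0$, $\gamma d^2\leq\gamma^3+d^3$, and $b=0$ at a minimizer. By continuity, we may assume in (\ref{cavity}) that $\nu$ has finite support.

Write $\sigma=(\sigma^-,\tau)\in\Sigma_{n-1}\times\{-1,+1\}$. The function
\[
\omega(q)=(1-\eps)\theta(q)+\gamma\bigl(q\zeta'(q)-\xi(q)\bigr)
\]
is a difference $\omega_1-\omega_0$ of nondecreasing functions vanishing at $0$. Let $y_1(\alpha)$, $y_0(\alpha)$ and $z(\alpha)$ have covariances $\iota\omega_1(q)$, $\iota\omega_0(q)$ and $\iota(\xi+\eps\chi)'(q)$. With all summands independent, define
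\[
\HH^1=\HH_{n,\eps}(\sigma,\alpha)+y_1(\alpha),\qquad\HH^0=\HH_{n-1,\eps'}(\sigma^-,\alpha)+\tau z(\alpha)+y_0(\alpha),
\]
and let $\varphi(\lambda)=\hat F(\sqrt\lambda\,\HH^1+\sqrt{1-\lambda}\,\HH^0)$.

The cascade recursion is additive over independent summands that involve disjoint sets of spins. For two replicas, given $(\iota,q)$, the spins of different summands are independent. In particular, $y_i$ adds $-\frac12\int_s^1\omega_i(q(u))\,du$ to $\hat F$ and does not change the law of the spins and of $(\iota,q)$. Since $(\eps-\gamma)\theta_\zeta+\omega=\theta_{\xi+\eps\chi}+\gamma\chi$, (\ref{rpc}) shows that the error term in (\ref{cavity}) is exactly $\varphi(1)-\varphi(0)$.

For two replicas, let $R$ and $R^-$ be the overlaps of $n$ and $n-1$ spins, and let $\delta=\iota(R-q)$. Put $\Delta(x,y)=\xi(x)-\xi(y)-\xi'(y)(x-y)$. By Taylor's formula,
\[
n\xi(R)-(n-1)\xi(R^-)=\tau^1\tau^2\xi'(R)-\theta(R)+O(1/n).
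\]
So the covariance of $\HH^1$ minus that of $\HH^0$ is
\[
W=(1-\eps)W'+\gamma W''+O(1/n),
\]
where
\[
W'=\iota\bigl[\tau^1\tau^2(\xi'(R)-\xi'(q))-\theta(R)+\theta(q)\bigr],\qquad W''=\iota\Delta(R,q)-\chi'(q)\delta.
\]
In particular, $|W|\leq C(|\delta|+1/n)$.

Let $\e_\lambda$ denote the expected Gibbs average along the interpolation. The variances are constant, so Gaussian integration by parts gives $\varphi'(\lambda)=-\frac12\e_\lambda W_{1,2}$ and, for a function $f$ of $k$ replicas,
\begin{equation}\label{deriv}
\frac d{d\lambda}\e_\lambda f=\e_\lambda f\Bigl(\sum_{l<l'\leq k}W_{l,l'}-k\sum_{l\leq k}W_{l,k+1}+\frac{k(k+1)}2W_{k+1,k+2}\Bigr).
\end{equation}
Since $|W|\leq C$, Gronwall's inequality gives $\e_\lambda f\leq C\e_1f$ for nonnegative functions $f$ of two replicas. Thus $\e_\lambda|W|^3\leq Cd^3$. With norms taken under $\e_1$, (\ref{deriv}) and H\"older's inequality give
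\begin{equation}\label{change}
|\e_0f-\e_1f|\leq Cd\,\|f\|_{3/2}.
\end{equation}
Applying (\ref{deriv}) twice, we also get $|\varphi'''|\leq Cd^3$. By the trapezoidal rule,
\begin{equation}\label{trap}
\varphi(1)-\varphi(0)=-\tfrac14(\e_0W+\e_1W)+O(d^3).
\end{equation}
We have $|\e_1W''|\leq C(d^2+b)$, and by (\ref{change}) the same bound holds for $\e_0W''$. It remains to show that $\e_0W'$ and $\e_1W'$ cancel.

At $\lambda=1$ the sites are exchangeable, so $\tau^1\tau^2$ can be replaced by $R$. This gives
\[
\e_1W'=\e_1\iota\Delta(R,q).
\]
At $\lambda=0$, given $(\iota,q)$, the product $\tau^1\tau^2$ is independent of $R^-=R+O(1/n)$. Write its conditional mean on $\{\iota=1\}$ as $q+e(q)$, and let $e=\iota e(q)$. Then
\[
\e_0W'=-\e_0\iota\Delta(q,R)+\e_0e\bigl(\xi'(R)-\xi'(q)\bigr)+O(1/n).
\]
Now $|\Delta(R,q)-\Delta(q,R)|\leq C|R-q|^3$. By (\ref{change}), it follows that
\[
\e_1\iota\Delta(R,q)-\e_0\iota\Delta(q,R)=O(d^3).
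\]
To bound the remaining term, note that $(\iota,q)$ has the same law at both endpoints. By exchangeability at $\lambda=1$ and (\ref{change}),
\[
\|e\|_3^3=\e_0\bigl(e|e|\tau^1\tau^2\bigr)-\e_1\bigl(e|e|\tau^1\tau^2\bigr)+O(b)\leq Cd\,\|e\|_3^2+Cb.
\]
Hence $\|e\|_3^3\leq C(d^3+b)$. Using (\ref{change}) once more, and then Taylor's formula under $\e_1$, we get
\[
\bigl|\e_0e\bigl(\xi'(R)-\xi'(q)\bigr)\bigr|\leq C(\|e\|_3d^2+b)\leq C(d^3+b).
\]
Thus $\e_0W'+\e_1W'=O(d^3+b+1/n)$, and (\ref{trap}) proves (\ref{cavity}).
\end{proof}

\textit{Summing the increments.} In proving (\ref{main}) we may assume that $N$ is large. Let $\Theta=N^{-3/4}\log^3N$, and take
\[
s=\Theta^{1/5}\quad\text{if }\beta_2\neq0,\qquad s=m^*(0)/2\quad\text{if }\beta_2=0.
\]
Then $L\leq C\log N$ for all $n\leq N$. By (\ref{upper}) with $2s$ in place of $s$, and Lemma \ref{LemP}(ii),
\begin{equation}\label{up}
f_N(2s)\leq\PP^*+C\Theta.
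\end{equation}
In the one case not covered by (\ref{upper}), when $2s=m^*(0)=1$, this holds because $f_N(1)=\log2+\xi(1)/2=\PP^*$.

For the lower bound on $f_N(s)$, define
\[
\eps_n=\frac12\,n^{-1/4}\Bigl(\frac{N+1-n}N\Bigr)^{3/4},\qquad k_n=\min(n,N+1-n),\qquad1\leq n\leq N.
\]
Then $\eta_n=(n\eps_n)^{-1}\leq4k_n^{-3/4}$. Differentiating in $n$ shows that
\[
0\leq\gamma_n=(n-1)(\eps_{n-1}-\eps_n)\leq\tfrac18(n-1)^{-1/4}+\tfrac38(N+1-n)^{-1/4}.
\]
So $\gamma_n\leq1$ and $\gamma_n^3\leq Ck_n^{-3/4}$. Let $m_n$ and $K_n$ correspond to a minimizer of $A_n(\eps_n,\cdot)$, and put $t_n=k_n^{-3/4}\log^3N$. Propositions \ref{PropConc} and \ref{PropCav} give
\begin{equation}\label{step}
\A_n(\eps_n)-\A_{n-1}(\eps_{n-1})\geq\PP_{\xi+\eps_n\chi}(m_n)-CK_nt_n.
\end{equation}

If $\beta_2=0$, then $K_n\leq1/s\leq C$. By Lemma \ref{LemChi}, the right-hand side of (\ref{step}) is then at least $\PP^*-Ct_n$. The same is true if $\beta_2\neq0$ and $K_n<8/c_0$.

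Suppose that $\beta_2\neq0$ and $K_n\geq8/c_0$. Then $\chi=0$, and there is $u>s$ with $t:=q(u)\geq K_nu/2$. On $[0,t)$ we have $m_n<u\leq c_0t/4$. So Lemma \ref{LemP}(iii) gives $\PP(m_n)\geq\PP^*+c(K_ns)^5$, and the right-hand side of (\ref{step}) is at least
\[
\PP^*+c(K_ns)^5-CK_nt_n\geq\PP^*-C(t_n/s)^{5/4}.
\]
In other words, a minimizer for which the overlap estimate is poor also has a large value of the Parisi functional.

We have $\sum_nt_n\leq CN\Theta$ and, for $s=\Theta^{1/5}$,
\[
\sum_n(t_n/s)^{5/4}\leq CN^{1/16}(\log N)^{15/4}\,\Theta^{-1/4}=CN\Theta.
\]
Also, $|\A_1(\eps_1)|\leq C$ and $|\A_N(\eps_N)-\A_N(0)|\leq CN\eps_N\leq C$. Summing (\ref{step}) over $2\leq n\leq N$ and recalling (\ref{fN}), we obtain
\begin{equation}\label{low}
f_N(s)\geq\PP^*-C\Theta.
\end{equation}

Finally, the function $f_N$, extended by $f_N(0)=F_N$, is nondecreasing and convex \cite{ChenConv}. Indeed, $\log Z_N=g(B_1)$ for a convex Lipschitz function $g$ of a standard Gaussian vector. The Bou\'e--Dupuis formula \cite{BD} then represents $Nf_N(s)$ as
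\[
\sup_a\e\Bigl[g\Bigl(B_1+s\int_0^1a\,dr\Bigr)-\frac s2\int_0^1|a|^2\,dr\Bigr],
\]
a supremum over adapted controls of convex functions of $s$. Therefore
\[
2f_N(s)-f_N(2s)\leq F_N\leq f_N(2s).
\]
Together with (\ref{up}) and (\ref{low}), this proves (\ref{main}) and completes the proof of Theorem \ref{Th1}.

By the same convexity,
\[
\frac{\Var(\log Z_N)}{2N}=f_N'(0)\leq\frac{f_N(2s)-F_N}{2s}\leq\frac{C\Theta}s,
\]
and our two choices of $s$ give the two statements of Corollary \ref{Cor}. \qed

\end{document}
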